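\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dd}{\mathfrak{d}}

\title[On the non-vanishing of finite and $p$-adic zeta values]{On the non-vanishing of finite and $p$-adic\\ zeta values of weights five and seven}
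\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k \geq 3$ be an odd integer. It is conjectured that there are infinitely many primes $p$ that do not divide the Bernoulli number $B_{p-k}$. For $k=3$ this has recently been proved. We settle the cases $k=5$ and $k=7$, and show that the primes in question have positive lower density. It follows that Zagier's dimension conjecture for finite multiple zeta values holds in all weights up to seven, and that each of the $p$-adic zeta values $\zeta_p(5)$ and $\zeta_p(7)$ is non-zero for a positive proportion of the primes.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $k \geq 3$ be an odd integer and let $p > k+1$ be a prime. The residue class of $B_{p-k}/k$ modulo $p$ plays the part of the zeta value $\zeta(k)$ in characteristic $p$. As $p$ varies, these classes define an element $Z(k)$ of the $\Q$-algebra $\A = \prod_p \F_p / \bigoplus_p \F_p$. A basic conjecture in the theory of finite multiple zeta values of Kaneko and Zagier (see \cite{Kaneko}) predicts that $Z(k)$ is non-zero, that is, that $(p,p-k)$ is a regular pair for infinitely many $p$.

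The same question arises in Iwasawa theory. The class of $B_{p-k}/k$ is the reduction of the $p$-adic zeta value $\zeta_p(k)$, and the non-vanishing of the latter is equivalent to a case of a conjecture of Schneider \cite{Schneider}. It is also equivalent to the non-vanishing of the $p$-adic regulator on $K_{2k-1}(\Z)$. If $p$ is fixed, then $\zeta_p(k) \neq 0$ for all but finitely many odd $k$, and Lai and Sprang \cite{LaiSprang} have shown that many of these values are irrational. If $k$ is fixed and $p$ varies, much less is known. Every regular prime $p>k+1$ satisfies $p \nmid B_{p-k}$, but the infinitude of regular primes is a notorious problem.

There has been recent progress in the case $k=3$, where the primes dividing $B_{p-3}$ are the Wolstenholme primes. Bachmann, using a determinant method due to Matsusaka, proved that there are infinitely many non-Wolstenholme primes. We take this attribution from \cite{Wolstenholme}, where it is shown that these primes have lower density greater than $0.29$; see \cite{Wieferich} for a parallel result on non-Wieferich primes. We do not know of an earlier proof, for any odd $k \geq 5$, that $Z(k) \neq 0$ or even that $\zeta_p(k) \neq 0$ for infinitely many $p$.

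In this article we treat the cases $k=5$ and $k=7$. Let $c$ be any rational number. We show that the set of primes $p$ with
\[
 B_{p-k}/k \not\equiv c \pmod p
\]
has lower density at least $1/14$ if $k=5$ and at least $1/100$ if $k=7$ (Theorem \ref{thm:main}). In particular, $Z(5)$ and $Z(7)$ are non-zero and indeed do not belong to $\Q$. This completes the proof of Zagier's dimension conjecture in all weights up to seven. These include all weights in which the predicted dimension is at most one.

The overall strategy is that of the determinant method: one constructs a non-zero determinant that acquires extra factors $p$ whenever the congruence in question holds at $p$, and compares with its absolute value. Arguments of this kind also underlie the algebraicity theorems of the Chudnovskys \cite{Chudnovsky} and of Bost \cite{Bost}. Our determinants are formed from the $q$-expansions of modular forms of large weight and of the Lambert series
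\[
 F = \frac{c}{2} + \sum_{n \geq 1} \frac{1}{n^k} \frac{q^n}{1-q^n}.
\]
Series of this type were brought into irrationality proofs by Beukers \cite{Beukers} and, for a fixed small prime $p$, by Calegari \cite{Calegari}. Here we stay in level one and use all primes at the same time.

More precisely, if $B_{p-k}/k \equiv c$ modulo $p$, then the first $p$ coefficients of $F$ are congruent to those of a modular form of weight $p-k$. Such forms span a space of dimension only about $p/12$, so that primes much larger than the size of the determinant still contribute. Although $F$ is essentially an Eichler integral of weight $1-k$, we differentiate it as if it had the odd weight $-k$. Since $-k \equiv p-k$ modulo $p$, the congruence then passes to all Serre derivatives of $F$ (\S \ref{subsec:Eisenstein}). Together with $1$ and $E_2$ we obtain $k+3$ series. The translates of $F$ under $\SL_2(\Z)$ in weight $-k$ span a space of the same dimension, and this leads to an essentially optimal zero estimate in \S \ref{subsec:zero}. The archimedean estimate is given in \S \ref{subsec:size}. The main loss comes from the denominators $n^k$, and the obvious bound for them is too weak already for $k=5$. We improve upon it in \S \ref{subsec:valuations} by means of the congruence between $E_2$ and $E_{p+1}$.

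As a concrete application, the numerator of $1 + 2^{-4} + \dots + (p-1)^{-4}$ is divisible by $p$ exactly once for a positive proportion of the primes $p$, and the same is true with exponent $6$ in place of $4$ (Example \ref{ex:harmonic}). The consequences for Schneider's conjecture and for class groups are recorded in \S \ref{subsec:applications}.

We stress that we do not prove the conjecture for all $k$. Our final inequality holds for every odd $k \geq 3$, but it is already vacuous for $k=9$. For $k=3$ it gives a smaller density than \cite{Wolstenholme}.

\subsection*{Notation and conventions}
The letter $p$ always denotes a prime. We write $v_p$ for the $p$-adic valuation and $\Z_{(p)}$ for its valuation ring in $\Q$. For $a \in \Z$ we put $\sigma_a(n) := \sum_{d \mid n} d^a$. The lower density of a set $P$ of primes is $\liminf_{x \to \infty} |\{p \in P : p \leq x\}| / \pi(x)$. For $\tau$ in the upper half plane we put $q := e^{2 \pi i \tau}$ and $\theta := q\, d/dq$. A congruence between power series modulo $(p^a, q^b)$ means that their coefficients of index less than $b$ lie in $\Z_{(p)}$ and agree modulo $p^a$. Implied constants may depend on $k$ and $c$, but on nothing else.

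\section{Preliminaries}

\subsection{Elementary divisors}
All our divisibility statements will come from the following standard fact.

\begin{lemma} \label{lem:minors}
Let $X$ be an $N \times n$ matrix over $\Z_{(p)}$, where $n \leq N$. Suppose that for $j=1, \dots, t$ the rows of $X$ modulo $p^j$ lie in a subgroup of $(\Z/p^j\Z)^n$ with at most $r_j$ generators. Then every $n \times n$ minor of $X$ has valuation at least $\sum_{j=1}^t \max(0, n-r_j)$.
\end{lemma}

\begin{proof}
Let $a_1, \dots, a_n \in \Z_{\geq 0} \cup \{\infty\}$ be the valuations of the elementary divisors of $X$. The minimal number of generators of the group spanned by the rows modulo $p^j$ is $|\{i : a_i < j\}|$, so this number is at most $r_j$. Every $n \times n$ minor has valuation at least $\sum_i a_i \geq \sum_{j=1}^t |\{i : a_i \geq j\}|$.
\end{proof}

\subsection{Modular forms}
We refer to \cite{Zagier} for background. For a subring $R$ of $\C$ and an even integer $w \geq 4$ we let $M_w(R)$ be the module of modular forms of weight $w$ for $\SL_2(\Z)$ with $q$-expansion in $R[[q]]$. It is free of rank at most $w/12+1$. We have the Eisenstein series
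\[
 G_w = -\frac{B_w}{2w} + \sum_{n \geq 1} \sigma_{w-1}(n) q^n \in M_w(\Q),
\]
and we write $E_w$ for its multiple with constant term $1$. The same formulae define the quasimodular form $E_2$. As usual, $\Delta = q \prod_{n \geq 1}(1-q^n)^{24}$. If $p \geq 5$, then $E_{p-1}$ and $E_{p+1}$ have coefficients in $\Z_{(p)}$ and
\begin{equation} \label{eqn:Hasse}
 E_{p-1} \equiv 1, \qquad E_{p+1} \equiv E_2 \pmod p;
\end{equation}
see \cite{Serre}. For a cusp form $f$ of weight $w$ we put
\[
 \|f\| := \sup_{\tau} \, (4 \pi \operatorname{Im} \tau)^{w/2} |f(\tau)|.
\]

\begin{lemma} \label{lem:sup-norm}
Let $1 \leq \nu \leq D$ be integers. Then
\[
 \log \| \Delta^{\nu} E_4^{3(D-\nu)} \| \leq D \left( 6 \log \frac{12 D}{e \nu} + 0.45 \right).
\]
\end{lemma}

\begin{proof}
Put $s := \nu/D$ and $u := 2 \pi \operatorname{Im} \tau$. It suffices to consider $\tau$ in the standard fundamental domain. There $u > 5.44$ and $|q| = e^{-u} < 0.00434$, so that
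\[
 \log |\Delta| \leq -u + \frac{24|q|}{1-|q|} \leq -u + 0.105
\]
and
\[
 |E_4| \leq 1 + 240 \Big(|q| + 9|q|^2 + \sum_{n \geq 3} n^4 |q|^n \Big) \leq 1 + 250 e^{-u}.
\]
We set $\lambda(u) := 3 \log(1+250 e^{-u})$. It is then enough to show that
\begin{equation} \label{eqn:sup-claim}
 6 \log(2u) - su + (1-s) \lambda(u) \leq 6 \log \frac{12}{es} + 0.33.
\end{equation}
For every $t>0$ the maximum of $6 \log(2u) - tu$ over $u>0$ is $6 \log (12/(et))$. If $u \geq 8$, then $\lambda(u) < 0.26$ and \eqref{eqn:sup-claim} follows. If $u \leq u_1$ and $\lambda(u) \leq \lambda_1$, then the left-hand side of \eqref{eqn:sup-claim} is at most
\[
 \lambda_1 + 6 \log(2u) - s\Big(1 + \frac{\lambda_1}{u_1}\Big) u
 \leq 6 \log \frac{12}{es} + \lambda_1 - 6 \log\Big(1 + \frac{\lambda_1}{u_1}\Big).
\]
On the intervals $[5.44,6]$, $[6,7]$ and $[7,8]$ we may take $(u_1, \lambda_1)$ to be $(6, 2.21)$, $(7, 1.45)$ and $(8, 0.62)$, respectively. In each case $\lambda_1 - 6 \log(1+\lambda_1/u_1) < 0.33$.
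\end{proof}

\subsection{Serre derivatives}
Let $w$ be an arbitrary integer, not necessarily even. For a holomorphic function $f$ on the upper half plane and $\gamma = (\gamma_{ab}) \in \SL_2(\Z)$ we put $J_{\gamma}(\tau) := \gamma_{21} \tau + \gamma_{22}$ and $(f|_w \gamma)(\tau) := J_{\gamma}(\tau)^{-w} f(\gamma \tau)$. The Serre derivative $\partial_w := \theta - \frac{w}{12} E_2$ satisfies
\begin{equation} \label{eqn:equivariance}
 \partial_w (f|_w \gamma) = (\partial_w f)|_{w+2} \gamma.
\end{equation}
We abbreviate $\partial_{w+2i-2} \circ \dots \circ \partial_{w+2} \circ \partial_w$ to $\partial_w^i$.

The ring $\mathcal{R} := \Z[\frac16][E_2,E_4,E_6]$ is a polynomial ring in three variables, graded by the weight. It is stable under $\theta$ by Ramanujan's identities
\[
 \theta E_2 = \frac{E_2^2-E_4}{12}, \qquad \theta E_4 = \frac{E_2E_4-E_6}{3}, \qquad \theta E_6 = \frac{E_2E_6-E_4^2}{2}.
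\]
Let $\delta$ be the derivation $\partial/\partial E_2$ of $\mathcal{R}$. The next lemma is an instance of the well-known $\mathfrak{sl}_2$-structure on quasimodular forms \cite[\S 5.3]{Zagier}.

\begin{lemma} \label{lem:sl2}
Fix $w \in \Z$. For $i \geq 0$ we have $\partial_w^i = \sum_{l=0}^i Q_{i,l} \theta^l$, where $Q_{i,l} \in \mathcal{R}$ is homogeneous of weight $2(i-l)$ and $Q_{i,i}=1$. If we put $Q_{i,l} := 0$ for $l>i$, then
\[
 \delta Q_{i,l} = -\frac{(l+1)(w+l)}{12} \, Q_{i,l+1}.
\]
In particular, the factor on the right does not depend on $i$.
\end{lemma}

\begin{proof}
Consider the free graded $\mathcal{R}$-module on symbols $X_l$ of weight $w+2l$, where $l \geq 0$. Extend $\theta$ and $\delta$ to it by the Leibniz rule and
\[
 \theta X_l := X_{l+1}, \qquad \delta X_l := \frac{l(w+l-1)}{12} X_{l-1}.
\]
Then $\delta \theta - \theta \delta$ acts on elements of weight $v$ as multiplication by $v/12$, as one checks on $E_2$, $E_4$, $E_6$ and the $X_l$. If $P$ has weight $v$ and $\delta P = 0$, it follows that $\delta(\theta P - \frac{v}{12} E_2 P) = 0$. By induction $\partial_w^i X_0 = \sum_l Q_{i,l} X_l$ is homogeneous of weight $w+2i$ and is killed by $\delta$. The formula follows on taking the coefficient of $X_l$ in $\delta(\partial_w^i X_0)$.
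\end{proof}

\section{The non-vanishing conjecture}

\subsection{Finite multiple zeta values}
For positive integers $k_1, \dots, k_r$ one defines
\[
 \zeta_{\A}(k_1, \dots, k_r) := \Big( \sum_{0<n_1< \dots <n_r<p} n_1^{-k_1} \cdots n_r^{-k_r} \bmod p \Big)_p \in \A.
\]
Let $\mathcal{Z}_{\A,w}$ be the $\Q$-span of these elements with $k_1 + \dots + k_r = w$. For odd $k \geq 3$ we put $Z(k) := (B_{p-k}/k \bmod p)_p \in \A$. One has $\zeta_{\A}(1,k-1) = \pm k Z(k)$, so that $Z(k) \in \mathcal{Z}_{\A,k}$. For this and for the following conjectures we refer to \cite{Kaneko}.

\begin{conj} \label{conj:non-vanishing}
Let $k \geq 3$ be odd. Then $Z(k) \neq 0$.
\end{conj}

\begin{conj}[Zagier] \label{conj:Zagier}
Define integers $d_n$ by $\sum_{n} d_n t^n = (1-t^2-t^3)^{-1}$, with $d_n=0$ for $n<0$. Then $\dim_{\Q} \mathcal{Z}_{\A,w} = d_{w-3}$ for all $w \geq 1$.
\end{conj}

In low weight the upper bound in Conjecture \ref{conj:Zagier} follows from explicit congruences of Hoffman \cite{Hoffman} and Zhao \cite{Zhao}, together with those of Hessami Pilehrood, Hessami Pilehrood and Tauraso \cite{HHT} in weight seven.

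\begin{prop} \label{prop:spanning}
The space $\mathcal{Z}_{\A,w}$ vanishes for $w=1,2,4$. For $w=3,5,6,7$ it is spanned by $Z(3)$, $Z(5)$, $Z(3)^2$ and $Z(7)$, respectively.
\end{prop}

\subsection{The relation to Schneider's conjecture}
Let $k \geq 3$ be odd and let $p > k+1$. Write $\omega$ for the Teichm\"uller character and put $\zeta_p(k) := L_p(k, \omega^{1-k})$, where $L_p$ denotes the Kubota--Leopoldt $L$-function. Since $\omega^{1-k} = \omega^{p-k}$ is non-trivial, the values of $L_p(s,\omega^{1-k})$ at integers lie in $\Z_p$ and are all congruent modulo $p$ by \cite[Corollary 5.13]{Washington}. Comparing $s=k$ with $s = 1-(p-k)$ we obtain
\begin{equation} \label{eqn:Kummer}
 \zeta_p(k) \equiv -\frac{B_{p-k}}{p-k} \equiv \frac{B_{p-k}}{k} \pmod p.
\end{equation}
Schneider's conjecture \cite{Schneider} for the field $\Q$, the prime $p$ and the twist $k$ can be stated as the injectivity of the localization map
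\[
 H^1(\Z[1/p], \Z_p(k)) \longrightarrow H^1(\Q_p, \Z_p(k)).
\]

\begin{prop} \label{prop:Schneider}
The following are equivalent.
\begin{enumerate}
\item The value $\zeta_p(k)$ is non-zero.
\item Schneider's conjecture holds for $\Q$, $p$ and $k$.
\item The syntomic regulator $K_{2k-1}(\Z) \otimes \Q_p \rightarrow \Q_p$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
This is a known consequence of the Iwasawa main conjecture. It is the special case of \cite[Theorem 4.12]{Nickel} in which the extension is $\Q(\mu_p)/\Q$, the twist is $k$ and the character is $\omega^{1-k}$.
\end{proof}

\subsection{The relation to Eisenstein series} \label{subsec:Eisenstein}
From now on we fix an odd integer $k \geq 3$ and a rational number $c$, and we put $m := k+3$.

\begin{definition}
We let $S = S(k,c)$ be the set of primes $p \geq k+4$ such that $c \in \Z_{(p)}$ and $B_{p-k}/k \equiv c$ modulo $p$.
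\end{definition}

As in the introduction we put
\[
 F := \frac{c}{2} + \sum_{n \geq 1} \sigma_{-k}(n) q^n.
\]
For each even $v \geq 4$ we fix a monomial $e_v$ of weight $v$ in $E_4$ and $E_6$. We define $m$ elements of $\Q[[q]]$ by
\begin{gather*}
 \Phi_i := e_{2k+4-2i} \, \partial_{-k}^i F \qquad (0 \leq i \leq k), \\
 \Phi_{k+1} := e_{k+5}, \qquad \Phi_{k+2} := e_{k+3} E_2.
\end{gather*}
They all converge for $|q|<1$.

\begin{lemma} \label{lem:congruence}
Let $p \in S$. Then each $\Phi_i$ is congruent modulo $(p,q^p)$ to an element of $M_{p+k+4}(\Z_{(p)})$.
\end{lemma}

\begin{proof}
The constant term of $G_{p-k}$ is $p$-integral and congruent to $B_{p-k}/(2k)$, hence to $c/2$. For $0<n<p$ we have $\sigma_{p-k-1}(n) \equiv \sigma_{-k}(n)$ modulo $p$. Thus $F \equiv G_{p-k}$ modulo $(p,q^p)$. The reduction of the operator $\partial_w$ modulo $p$ depends only on $w$ modulo $p$. Therefore $\partial_{-k}^i F$ is congruent modulo $(p,q^p)$ to $\partial_{p-k}^i G_{p-k}$, which lies in $M_{p-k+2i}(\Z_{(p)})$. This settles the cases $i \leq k$. By \eqref{eqn:Hasse} the two remaining series are congruent to $e_{k+5}E_{p-1}$ and $e_{k+3}E_{p+1}$.
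\end{proof}

\section{Determinants of $q$-expansions}

\subsection{A zero estimate} \label{subsec:zero}
Let $D$ be a positive integer. The proof of the following result uses modular Wronskians, as in work of Mason \cite{Mason}.

\begin{prop} \label{prop:zero}
Let $g_0, \dots, g_{m-1} \in M_{12D}(\C)$ be not all zero. Then $R := \sum_i g_i \Phi_i$ is non-zero and $\ord_q(R) \leq mD + m^2/6$.
\end{prop}

\begin{proof}
Put $w := 12D+k+4$ and define differential operators
\[
 L := \sum_{i=0}^k g_i e_{2k+4-2i} \partial_{-k}^i, \qquad
 L' := g_{k+1} e_{k+5} + 12 g_{k+2} e_{k+3} \partial_{-1}.
\]
As $12 \partial_{-1}(1) = E_2$, we have $R = L'(1) + L(F)$. Since $1|_{-1} \gamma = J_{\gamma}$, it follows from \eqref{eqn:equivariance} that
\begin{equation} \label{eqn:R-translates}
 R|_w \gamma = L'(J_{\gamma}) + L(F|_{-k} \gamma) \qquad (\gamma \in \SL_2(\Z)).
\end{equation}

We first determine the $\C$-span $W$ of the pairs $(J_{\gamma}, F|_{-k}\gamma)$. Write $\Pol_n$ for the space of polynomials in $\tau$ of degree at most $n$. The series $\theta^k F$ is obtained from $G_{k+1}$ by omitting the constant term, which is non-zero. Hence there is an $a \in \C^{\times}$ such that $\mathcal{E} := F + a \tau^k$ satisfies $\theta^k \mathcal{E} = G_{k+1}$. Bol's identity $\theta^k(f|_{1-k}\gamma) = (\theta^k f)|_{k+1}\gamma$ shows that $\mathcal{E}|_{1-k}\gamma - \mathcal{E} \in \Pol_{k-1}$. Therefore
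\begin{equation} \label{eqn:F-translates}
 F|_{-k}\gamma = J_{\gamma} \cdot (\mathcal{E}|_{1-k}\gamma) - a \cdot (\tau^k|_{-k}\gamma) \in J_{\gamma} \mathcal{E} + \Pol_k.
\end{equation}
We claim that
\begin{equation} \label{eqn:W}
 W = \{ (\ell, \ell \mathcal{E} + P) : \ell \in \Pol_1, \ P \in \Pol_k \}.
\end{equation}
One inclusion is \eqref{eqn:F-translates}. For the other, note that $W$ contains $(1,F)$ and is stable under $\tau \mapsto \tau+1$. Taking $\gamma$ with $J_{\gamma} = \tau$ in \eqref{eqn:F-translates}, we see that $W$ contains a pair $(\tau, \tau F + Q)$, where $Q$ is a polynomial of degree exactly $k+1$. As $F$ is periodic, $W$ then contains $(0, Q(\tau+1)-Q(\tau))$. The second entry has degree exactly $k$, so its translates span $\Pol_k$. This proves \eqref{eqn:W}. In particular, $\dim W = m$.

Suppose that $R=0$. By \eqref{eqn:R-translates} and \eqref{eqn:W} the operator $L$, which has order at most $k$, annihilates $\Pol_k$. Thus $L=0$. Then $L'$ annihilates $\Pol_1$ and is zero as well. This forces all $g_i$ to vanish, contrary to our assumption.

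So the functions $R|_w \gamma$ span a space of some dimension $r$ with $1 \leq r \leq m$. By \eqref{eqn:R-translates} and \eqref{eqn:F-translates} its elements are polynomials in $\tau$ whose coefficients are holomorphic functions of $q$ on $|q|<1$. Choose a basis $R_1 = R, R_2, \dots, R_r$ and consider the Wronskian
\[
 V := \det(\theta^{i-1} R_j)_{1 \leq i,j \leq r} = \det(\partial_w^{i-1} R_j)_{1 \leq i,j \leq r} \neq 0.
\]
By \eqref{eqn:equivariance} it transforms in weight $r(w+r-1)$ by a character of $\SL_2(\Z)$, and the order of any such character divides $12$. Thus $V^{12}$ is periodic. Being a polynomial in $\tau$ with coefficients as above, it is a holomorphic function of $q$ on $|q|<1$. So $V^{12}$ is a non-zero modular form of weight $12r(w+r-1)$. The first column of the determinant is divisible by $q^{\ord_q(R)}$, and the valence formula gives
\[
 12 \, \ord_q(R) \leq \ord_q(V^{12}) \leq r(w+r-1) \leq m(12D+2m). \qedhere
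\]
\end{proof}

We can now define our determinant. Put $N := mD$ and $N' := N+m^2$, and let
\[
 f_{\nu} := \Delta^{\nu} E_4^{3(D-\nu)} \in M_{12D}(\Z) \qquad (1 \leq \nu \leq D).
\]
These are linearly independent cusp forms. Consider the $N \times N'$ matrix whose rows consist of the coefficients of $q, q^2, \dots, q^{N'}$ in the series $f_{\nu} \Phi_i$. It has rank $N$ by Proposition \ref{prop:zero}.

\begin{definition}
We choose indices $1 \leq n_1 < \dots < n_N \leq N'$ such that the corresponding columns are linearly independent, and we let $\dd_D \in \Q^{\times}$ be the determinant formed by these columns.
\end{definition}

Note that $t \leq n_t \leq t+m^2$ for all $t$. In what follows $D$ is assumed to be sufficiently large.

\subsection{The archimedean estimate} \label{subsec:size}
We apply Cauchy's estimate with a radius that depends on the column, in the spirit of the refinements by convexity of Calegari, Dimitrov and Tang \cite{CDT}.

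\begin{prop} \label{prop:size}
We have $\log |\dd_D| \leq m(6 \log m + 0.45) D^2 + O(D \log D)$.
\end{prop}

\begin{proof}
Let $1 \leq n \leq N'$ and put $u := 6D/n$. Then $u \geq 6/(m+1)$, so the $\Phi_i$ are bounded on the circle $|q| = e^{-u}$ by a constant $C$ that is independent of $n$ and $D$. On this circle we have $|f_{\nu}| \leq (2u)^{-6D} \|f_{\nu}\|$. Hence the coefficient of $q^n$ in $f_{\nu} \Phi_i$ has absolute value at most
\[
 C \|f_{\nu}\| (2u)^{-6D} e^{nu} = C \|f_{\nu}\| \Big( \frac{en}{12D} \Big)^{6D}.
\]
Expanding the determinant we find that
\[
 \log |\dd_D| \leq \log(N! \, C^N) + m \sum_{\nu=1}^D \log \|f_{\nu}\| + 6D \sum_{t=1}^N \log \frac{e(t+m^2)}{12D}.
\]
The first term is $O(D \log D)$. By Lemma \ref{lem:sup-norm} and Stirling's formula, the second is at most $m(6 \log 12 + 0.45) D^2 + O(D \log D)$, and the third equals $6m \log(m/12) D^2 + O(D \log D)$.
\end{proof}

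\subsection{The non-archimedean estimates} \label{subsec:valuations}
The coefficients of the $\Phi_i$ of index less than $p^2$ have at most $p^k$ in their denominators. The following lemma shows that the polar parts of the series $f_{\nu} \Phi_i$ satisfy many linear relations. It does not require that $p \in S$. For $1 \leq j \leq k$ we put
\[
 s_j := k + (k-1) + \dots + (k-j+1).
\]

\begin{lemma} \label{lem:polar}
Let $p \geq k+4$ be such that $c \in \Z_{(p)}$, and let $1 \leq j \leq k$. Then the series $p^k f_{\nu} \Phi_i$ are $p$-integral modulo $q^{p^2}$. Their images in $(\Z/p^j\Z)[q]/(q^{p^2})$ lie in a subgroup with at most
\[
 jD + s_j p/12 + O(1)
\]
generators.
\end{lemma}

\begin{proof}
For $i>k$ the series $p^k f_{\nu} \Phi_i$ vanishes modulo $p^k$, so we may assume that $i \leq k$. For $l \geq 0$ we put
\[
 U_l := \sum_{n=1}^{p-1} n^l \sigma_{-k}(n) q^{np} \in \Z_{(p)}[q].
\]
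Then $\theta^l U_0 = p^l U_l$. As $\sigma_{-k}(np) = (1+p^{-k}) \sigma_{-k}(n)$ for $0<n<p$, we have $p^k F \equiv U_0$ modulo $(p^k, q^{p^2})$. Let $Q_{i,l}$ be as in Lemma \ref{lem:sl2} with $w=-k$. Then
\begin{equation} \label{eqn:polar-1}
 p^k \partial_{-k}^i F \equiv \sum_{l=0}^k p^l Q_{i,l} U_l \mod (p^k, q^{p^2}),
\end{equation}
which contains the first assertion.

By \eqref{eqn:Hasse} we may write
\[
 E_2 = \frac{E_{p+1}}{E_{p-1}} + pY \qquad \mbox{with } Y \in \Z_{(p)}[[q]].
\]
For $Q \in \mathcal{R}$ let $\widetilde{Q} \in \Z_{(p)}[[q]]$ be the result of substituting $E_{p+1}/E_{p-1}$ for $E_2$. By Lemma \ref{lem:sl2} there are constants $\kappa_{l,a} \in \Z[\frac16]$, independent of $i$, such that $\delta^a Q_{i,l} = \kappa_{l,a} Q_{i,l+a}$. Taylor's formula thus reads
\[
 Q_{i,l} = \sum_{a=0}^{k-l} \frac{\kappa_{l,a}}{a!} (pY)^a \widetilde{Q}_{i,l+a}.
\]
Inserting this into \eqref{eqn:polar-1} we obtain
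\begin{equation} \label{eqn:polar-2}
 p^k f_{\nu} \Phi_i \equiv \sum_{b=0}^k p^b \, T_b \, f_{\nu} e_{2k+4-2i} \widetilde{Q}_{i,b} \mod (p^k, q^{p^2}),
\end{equation}
where $T_b := \sum_{l+a=b} \kappa_{l,a} Y^a U_l / a!$. The series $T_b$ lies in $\Z_{(p)}[[q]]$ since $p>k$, and it depends on neither $i$ nor $\nu$.

The polynomial $Q_{i,b}$ is zero or homogeneous of weight $2(i-b)$. So its degree in $E_2$ is at most $k-b$, and
\[
 f_{\nu} e_{2k+4-2i} \widetilde{Q}_{i,b} \in E_{p-1}^{-(k-b)} M_{w_b}(\Z_{(p)}),
\]
where $w_b := 12D + 2k+4-2b + (k-b)(p-1)$. This module is also independent of $i$ and $\nu$, and its rank is at most $D + (k-b)p/12 + O(1)$. Modulo $p^j$ only the terms with $b<j$ survive in \eqref{eqn:polar-2}. Adding up their ranks proves the lemma.
\end{proof}

We define two continuous, compactly supported functions on $[0,\infty)$ by
\begin{align*}
 \alpha(x) & := \max\big(0, \, \min(x,m) - 1 - x/12\big), \\
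 \beta(x) & := \sum_{j=1}^k \max\big(0, \, \min(m-x, \, j + s_j x/12)\big).
\end{align*}
We write $1_S$ for the indicator function of $S$.

\begin{prop} \label{prop:valuations}
The following hold.
\begin{enumerate}
\item We have $\sum_{p^2 \leq N'} v_p(\dd_D) \log p \geq -O(D^{3/2})$.
\item If $p^2 > N'$, then $v_p(\dd_D) \geq 1_S(p) D \alpha(p/D) - D \beta(p/D) - O(1)$.
\item If $p > N'$, then $v_p(\dd_D) \geq 0$.
\end{enumerate}
\end{prop}

\begin{proof}
The denominator of each entry of our matrix divides a fixed multiple of $\mathrm{lcm}(1, \dots, N')^k$. This gives (3). It also shows that the sum in (1) is at least $-N(k \pi(\sqrt{N'}) \log N' + O(1))$, which proves (1).

Now let $p^2>N'$. As $D$ is large, we have $p \geq k+4$ and $c \in \Z_{(p)}$. Let $X^-$ be the matrix formed by the columns with $n_t<p$, and let $X^+$ be formed by the remaining columns. They have
\[
 n^- = \min(p,N) + O(1) \qquad \mbox{and} \qquad n^+ = \max(0,N-p) + O(1)
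\]
columns, respectively. By Laplace expansion, $\dd_D$ is a signed sum of products of a maximal minor of $X^-$ and a maximal minor of $X^+$.

The matrix $X^-$ is $p$-integral. If $p \in S$, then by Lemma \ref{lem:congruence} all the series $f_{\nu} \Phi_i$ are congruent modulo $(p,q^p)$ to elements of $M_{12D+p+k+4}(\Z_{(p)})$. Hence $X^-$ has rank at most $D + p/12 + O(1)$ modulo $p$. By Lemma \ref{lem:minors} its maximal minors then have valuation at least $D \alpha(p/D) - O(1)$.

By Lemma \ref{lem:polar} we may apply Lemma \ref{lem:minors} to $p^k X^+$ with $t=k$ and $r_j = jD + s_jp/12 + O(1)$. So the maximal minors of $X^+$ have valuation at least
\[
 -k n^+ + \sum_{j=1}^k \max(0, n^+-r_j) = -\sum_{j=1}^k \min(n^+, r_j) \geq -D \beta(p/D) - O(1).
\]
This proves (2).
\end{proof}

\subsection{The density theorem}
The graph of $\alpha$ is a triangle with base $[12/11, 12(m-1)]$ and height $(11m-12)/12$. The region under the $j$-th summand of $\beta$ arises from a triangle of area $m^2/2$ by removing the triangle bounded by the vertical axis and the graphs of $m-x$ and $j+s_jx/12$. We thus have
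\begin{equation} \label{eqn:integrals}
 \int_0^{\infty} \alpha = \frac{(11m-12)^2}{22}, \qquad
 \int_0^{\infty} \beta = \frac{km^2}{2} - \sum_{j=1}^k \frac{6(m-j)^2}{12+s_j}.
\end{equation}
We put
\[
 \eta_k := \int_0^{\infty} \alpha - \int_0^{\infty} \beta - m(6 \log m + 0.45).
\]

\begin{prop} \label{prop:density}
The set of primes not in $S$ has lower density at least
\[
 \frac{\eta_k}{(m-1)(11m-12)}.
\]
\end{prop}

\begin{proof}
As $\dd_D$ is a non-zero rational number, we have $\log |\dd_D| = \sum_p v_p(\dd_D) \log p$. We apply Proposition \ref{prop:valuations}, using part (2) for $\sqrt{N'} < p \leq 12mD$ and part (3) for larger $p$, where $\alpha(p/D) = \beta(p/D) = 0$. This yields
\[
 \log |\dd_D| \geq D \sum_{p \in S} \alpha(p/D) \log p - D \sum_p \beta(p/D) \log p - O(D^{3/2}).
\]
Here the primes $p \leq \sqrt{N'}$ have been included in both sums at a cost of $O(D^{3/2})$. By the prime number theorem we have $\sum_p \phi(p/D) \log p = D \int_0^{\infty} \phi + o(D)$ for $\phi \in \{\alpha, \beta\}$. A comparison with Proposition \ref{prop:size} now shows that
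\[
 \sum_{p \notin S} \alpha(p/D) \log p \geq (\eta_k - o(1)) D.
\]
Given a large real number $x$, take $D := \lfloor x/(12(m-1)) \rfloor$. Then only primes $p \leq x$ contribute to the sum, and each of them contributes at most $\frac{11m-12}{12} \log x$. The result follows.
\end{proof}

\begin{theorem} \label{thm:main}
Let $c \in \Q$. Then the set of primes $p$ such that
\[
 B_{p-k}/k \not\equiv c \pmod p
\]
has lower density at least $1/10$ if $k=3$, at least $1/14$ if $k=5$, and at least $1/100$ if $k=7$. In particular, $Z(k) \notin \Q$ and Conjecture \ref{conj:non-vanishing} holds for these $k$.
\end{theorem}

\begin{proof}
For $k=3$, $5$ and $7$ the sum in \eqref{eqn:integrals} equals, respectively,
\begin{gather*}
 \frac{150}{15} + \frac{96}{17} + \frac{54}{18} > 18.64, \qquad
 \frac{294}{17} + \frac{216}{21} + \frac{150}{24} + \frac{96}{26} + \frac{54}{27} > 39.52, \\
 \frac{486}{19} + \frac{384}{25} + \frac{294}{30} + \frac{216}{34} + \frac{150}{37} + \frac{96}{39} + \frac{54}{40} > 64.95.
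\end{gather*}
We obtain the following bounds.
\[
\begin{array}{c|c|c|c|c|c}
 k & m & \int \alpha & \int \beta & m(6 \log m + 0.45) & \eta_k \\ \hline
 3 & 6 & >132.54 & <35.36 & <67.21 & >29.97 \\
 5 & 8 & >262.54 & <120.48 & <103.42 & >38.64 \\
 7 & 10 & >436.54 & <285.05 & <142.66 & >8.83
\end{array}
\]
The corresponding values of $(m-1)(11m-12)$ are $270$, $532$ and $882$. Now apply Proposition \ref{prop:density}.
\end{proof}

\begin{remark}
Without Lemma \ref{lem:polar} one would have to replace $\int \beta$ by $km^2/2$, and only the case $k=3$ would survive. For $k=9$ one finds that $\eta_9 < -80$. We make no claim about Conjecture \ref{conj:non-vanishing} for $k \geq 9$.
\end{remark}

\subsection{Applications to the conjectures of Zagier and Schneider} \label{subsec:applications}
We now specialize to $c=0$.

\begin{corollary}
Zagier's dimension conjecture (Conjecture \ref{conj:Zagier}) holds in every weight $w \leq 7$.
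\end{corollary}

\begin{proof}
For $w = 1, \dots, 7$ the predicted dimensions are $0,0,1,0,1,1,1$. The elements $Z(3)$, $Z(5)$ and $Z(7)$ are non-zero by Theorem \ref{thm:main}, and so is $Z(3)^2$ as $\A$ is reduced. The claim follows from Proposition \ref{prop:spanning}.
\end{proof}

\begin{corollary}
Let $k=5$ (resp.~$k=7$). Then the following hold for all $p$ in a set of primes of lower density at least $1/14$ (resp.~$1/100$).
\begin{enumerate}
\item The value $\zeta_p(k)$ is a $p$-adic unit.
\item Schneider's conjecture holds for $\Q$, $p$ and $k$.
\item The syntomic regulator $K_{2k-1}(\Z) \otimes \Q_p \rightarrow \Q_p$ is an isomorphism.
\item The $\omega^k$-eigenspace of the $p$-part of the class group of $\Q(\mu_p)$ is trivial.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $p>k+1$ be a prime with $p \nmid B_{p-k}$. Then (1) follows from \eqref{eqn:Kummer}, and (2) and (3) follow from Proposition \ref{prop:Schneider}. Finally, Herbrand's theorem \cite[Theorem 6.17]{Washington} says that the eigenspace in (4) can be non-trivial only if $p \mid B_{p-k}$. So the result follows from Theorem \ref{thm:main}.
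\end{proof}

\begin{example} \label{ex:harmonic}
For odd $k \geq 3$ and $p \geq k+2$ a classical congruence of Glaisher (see \cite{Zhao}) states that
\[
 \sum_{n=1}^{p-1} \frac{1}{n^{k-1}} \equiv \frac{k-1}{k} \, p B_{p-k} \pmod{p^2}.
\]
Thus $\sum_{n<p} n^{-4}$ has $p$-adic valuation exactly $1$ for a set of primes of lower density at least $1/14$. The same holds for $\sum_{n<p} n^{-6}$ with lower density at least $1/100$.
\end{example}

\begin{thebibliography}{HHT14}

\bibitem[Beu87]{Beukers}
F.~Beukers, \emph{Irrationality proofs using modular forms}, Ast\'erisque \textbf{147--148} (1987), 271--283.

\bibitem[Bos01]{Bost}
J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{93} (2001), 161--221.

\bibitem[Cal05]{Calegari}
F.~Calegari, \emph{Irrationality of certain $p$-adic periods for small $p$}, Int. Math. Res. Not. (2005), no.~20, 1235--1249.

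\bibitem[CC85]{Chudnovsky}
D.~V.~Chudnovsky and G.~V.~Chudnovsky, \emph{Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations}, Number theory (New York, 1983--84), Lecture Notes in Math., vol.~1135, Springer, 1985, pp.~52--100.

\bibitem[CDT24]{CDT}
F.~Calegari, V.~Dimitrov, and Y.~Tang, \emph{The linear independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$}, arXiv:2408.15403.

\bibitem[HHT14]{HHT}
Kh.~Hessami Pilehrood, T.~Hessami Pilehrood, and R.~Tauraso, \emph{New properties of multiple harmonic sums modulo $p$ and $p$-analogues of Leshchiner's series}, Trans. Amer. Math. Soc. \textbf{366} (2014), 3131--3159.

\bibitem[Hof15]{Hoffman}
M.~E.~Hoffman, \emph{Quasi-symmetric functions and mod $p$ multiple harmonic sums}, Kyushu J. Math. \textbf{69} (2015), 345--366.

\bibitem[Kan19]{Kaneko}
M.~Kaneko, \emph{An introduction to classical and finite multiple zeta values}, Publ. Math. Besan\c{c}on (2019), no.~1, 103--129.

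\bibitem[LS23]{LaiSprang}
L.~Lai and J.~Sprang, \emph{Many $p$-adic odd zeta values are irrational}, arXiv:2306.10393.

\bibitem[Mor26a]{Wolstenholme}
\emph{More than one quarter of primes are non-Wolstenholme}, preprint, arXiv:2612.34727.

\bibitem[Mor26b]{Wieferich}
\emph{More than one third of primes are non-Wieferich}, preprint, arXiv:2612.36233.

\bibitem[Nic21]{Nickel}
A.~Nickel, \emph{On the $p$-adic Beilinson conjecture and the equivariant Tamagawa number conjecture}, arXiv preprint (2019), version of 2nd October 2021.

\bibitem[Sch79]{Schneider}
P.~Schneider, \emph{\"Uber gewisse Galoiscohomologiegruppen}, Math. Z. \textbf{168} (1979), 181--205.

\bibitem[Ser73]{Serre}
J.-P.~Serre, \emph{Congruences et formes modulaires (d'apr\`es H.~P.~F.~Swinnerton-Dyer)}, S\'eminaire Bourbaki, Exp.~416, Lecture Notes in Math., vol.~317, Springer, 1973, pp.~319--338.

\bibitem[Was97]{Washington}
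L.~C.~Washington, \emph{Introduction to cyclotomic fields}, second ed., Graduate Texts in Mathematics, vol.~83, Springer, 1997.

\bibitem[Zag08]{Zagier}
D.~Zagier, \emph{Elliptic modular forms and their applications}, The 1-2-3 of modular forms, Springer, 2008, pp.~1--103.

\bibitem[Zha08]{Zhao}
J.~Zhao, \emph{Wolstenholme type theorem for multiple harmonic sums}, Int. J. Number Theory \textbf{4} (2008), 73--106.

\end{thebibliography}

\end{document}
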